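\documentclass{amsart}
\usepackage{amsmath,amssymb}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\newcommand{\coh}{\mathrm{H}}
\newcommand{\cH}{\mathcal H}
\newcommand{\cN}{\mathcal N}
\newcommand{\cO}{\mathcal O}
\newcommand{\cD}{\mathcal D}
\newcommand{\Po}{\mathcal P}
\newcommand{\Z}{\mathbb Z}
\newcommand{\N}{\mathbb N}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\End}{\mathrm{End}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\newcommand{\ind}{\mathrm{ind}}
\newcommand{\Rind}{\mathbf{R}\mathrm{ind}}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fu}{\mathfrak u}
\newcommand{\fn}{\mathfrak n}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\Sym}{\mathfrak S}
\newcommand{\eps}{\varepsilon}
\newcommand{\ol}{\overline}
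\newcommand{\pr}[2]{\langle #1,#2^\vee\rangle}

\begin{document}

\title[Cohomology of the first Frobenius kernel]{Cohomology of the first Frobenius kernel\\ in small characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine the cohomology algebra $\coh^*(G_1,k)$ of the first Frobenius kernel of a simple, simply connected group in every good characteristic, and of $\GL_n$ in every characteristic. It is the algebra of regular functions on $G/C$, where $C$ is the reduced centralizer of a generic element of the restricted nullcone. In all but seven cases of bad characteristic, we show that $\coh^*(G_1,k)$ is still an integrally closed domain. The method rests on a parity like that seen in the bifunctor cohomology of twisted tensor powers of the adjoint representation.
\end{abstract}

\maketitle
\setcounter{section}{-1}

\section{Introduction}

Let $G$ be a connected reductive group over an algebraically closed field $k$ of characteristic $p>0$, with Lie algebra $\fg$ and first Frobenius kernel $G_1$. The algebra $\coh^*(G_1,k)$, which is also the restricted cohomology of $\fg$, underlies the theory of support varieties and many computations for $G$ and for the finite groups of Lie type. When $p$ exceeds the Coxeter number $h$, it is the coordinate algebra of the nilpotent cone, by work of Friedlander--Parshall \cite{FP1} and Andersen--Jantzen \cite{AJ}.

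For a fixed prime, however, all but finitely many simple groups have $p\le h$, and there the determination of this algebra has remained open, even for $\GL_n$. Some special cases are treated in \cite{AJ}, and $\coh^2(G_1,k)$ is known \cite{BNP,W}. The spectrum is homeomorphic to the restricted nullcone
\[ \cN=\{x\in\fg : x^{[p]}=0\} \]
\cite{J1,SFB}, which in good characteristic is the closure of an explicitly known orbit \cite{NPV,CLNP}. This describes the algebra only up to nilpotent elements and $p$-th roots. The closest earlier work is that of Bendel, Nakano, Parshall and Pillen \cite{BNPP}, who solved the analogous problem for small quantum groups over $\mathbb C$ under mild restrictions on the root of unity. For $G_1$, their method depends on additional hypotheses.

Our main result, contained in Theorem \ref{main} and Proposition \ref{SL}, is an isomorphism of $G$-algebras
\begin{equation}\label{intro}
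\coh^*(G_1,k)^{(-1)}~\cong~k[G/C].
\end{equation}
Here $C$ is the reduced centralizer of a point in the dense orbit of $\cN$, and $(-)^{(-1)}$ removes a Frobenius twist. This holds for $G$ simple and simply connected whenever $p$ is good, and for $G=\GL_n$ and all $p$. Except for $\SL_n$ with $p\mid n$, the right hand side is the normalization of $k[\cN]$. For $\GL_n$ we obtain in Theorem \ref{GL} the presentation
\[ \coh^*((\GL_n)_1,k)~\cong~k[x_{ij}]\big/\big((x^p)_{ij},\,c_1(x),\dots,c_n(x)\big),\qquad \deg x_{ij}=2, \]
where the $c_i(x)$ are the coefficients of the characteristic polynomial of $x=(x_{ij})$.

Most of the argument needs only the following hypothesis, which is in force throughout the paper.
\begin{quote}
$(*)$\quad $p\ge5$ if $G$ has a factor of type $G_2$ or $F_4$, and $p\ge7$ if $G$ has a factor of type $E_8$.
\end{quote}
Under $(*)$, we prove that $\coh^*(G_1,k)$ is an integrally closed domain and that the $G_1$-cohomology of each induced module is torsion-free over it. For the bad primes allowed by $(*)$, we obtain (\ref{intro}) with $C$ replaced by a subgroup scheme having the same $k$-points, whose scheme structure we do not determine. We prove nothing about the seven pairs of a type and a prime excluded by $(*)$.

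Our method rests on a parity also seen in the work of Franjou and Friedlander \cite{FF} on bifunctor cohomology. Their basic computation, which we use in \S5, gives
\begin{equation}\label{FF}
\coh^*(\GL_n,(\gl_n^{\otimes d})^{(1)})~\cong~(k[e]/e^p)^{\otimes d}\otimes k\Sym_d,\qquad n\ge pd,
\end{equation}
with $e$ of degree $2$. They reach other coefficients by passing to direct summands of tensor powers \cite[\S4]{FF} and, following Touz\'e, by using long exact sequences which break up because their terms lie in even degrees \cite[\S5.3]{FF}. We show that the evenness of (\ref{FF}) persists outside the stable range and in other types, and that the summands of tensor powers are numerous enough to detect all of $\coh^*(G_1,k)$.

In \S1, we define even complexes of $G$-modules, adapting the parity conditions of Cline, Parshall and Scott \cite{CPS}, and show that tensoring with the Frobenius twist of a minuscule module preserves parity. Types $G_2$, $F_4$ and $E_8$ have no nontrivial minuscule modules, and \S2 proves the same statement for the dominant short root. This choice of building blocks is borrowed from the study of parity sheaves in \cite{JMW}. In \S3, we pass to summands of tensor products and deduce a parity theorem for $G_1$-cohomology. The structure of $\coh^*(G_1,k)$ is derived in \S4. In \S5, we return to bifunctor cohomology to obtain generators for $\GL_n$, and we treat $\SL_n$.

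\section{Even complexes and minuscule modules}\label{even}

We follow the conventions of \cite{J}. Fix a split $\mathbb F_p$-form of $G$ and a split maximal torus, with character group $X$, roots $\Phi$, positive roots $\Phi^+$ and Weyl group $W$. Let $\rho$ be half the sum of the positive roots. The Borel subgroup $B$ corresponds to the negative roots; its unipotent radical is $U$, with Lie algebra $\fu$. For $\lambda$ dominant, $\nabla(\lambda)=\ind_B^G\lambda$ is the induced module and $\Delta(\lambda)$ the Weyl module. Until Theorem \ref{domain}, \emph{we assume that the derived group of $G$ is simply connected}.

Let $\cD$ be the bounded derived category of finite dimensional $G$-modules. We use Kempf's theorem and the tensor identity without comment, together with
\begin{equation}\label{orth}
\Ext^i_G(\Delta(\lambda),\nabla(\mu))=\begin{cases}k&\text{if }\lambda=\mu,\ i=0,\\0&\text{otherwise}\end{cases}
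\end{equation}
\cite[II.4.13]{J}. Tensor products and direct summands of modules with a good filtration have a good filtration \cite[II.4.16, II.4.21]{J}.

For $\chi\in X$ and $z\in\rho+X$, set
\[ \eps(\chi)=\sum_{\gamma\in\Phi^+}\pr{\chi}{\gamma},\qquad
\delta(z)=\sum_{\gamma\in\Phi^+}\left(\Big\lceil \frac{\pr{z}{\gamma}}{p}\Big\rceil-\Big\lceil \frac{\pr{\rho}{\gamma}}{p}\Big\rceil\right). \]
The function $\eps$ is even on $\Z\Phi$. In what follows, $\equiv$ denotes congruence modulo $2$. A simple reflection $s_\alpha$ permutes $\Phi^+\setminus\{\alpha\}$, so
\begin{equation}\label{delta}
\delta(z+p\chi)=\delta(z)+\eps(\chi),\qquad \delta(s_\alpha z)\equiv\delta(z)+1\quad\text{if }p\nmid\pr{z}{\alpha}.
\end{equation}

\begin{defn}
A complex $M\in\cD$ is \emph{even} if, for every dominant $\lambda$,
\[ \Ext_G^i(\Delta(\lambda),M)=0\quad\text{unless}\quad i\equiv\delta(\lambda+\rho). \]
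A shift of an even complex is called a \emph{parity complex}.
\end{defn}

Even complexes are closed under extensions and direct summands. Since $\delta(\rho)=0$, the trivial module is even, and $\coh^i(G,M)=0$ for $M$ even and $i$ odd.

\begin{lemma}\label{cells}
A complex is even if and only if it is an iterated extension of complexes $\nabla(\lambda)[-i]$ with $i\equiv\delta(\lambda+\rho)$.
\end{lemma}

\begin{proof}
These complexes are even by (\ref{orth}). Conversely, any $M\in\cD$ lies in the triangulated subcategory generated by finitely many modules $\nabla(\lambda_1),\dots,\nabla(\lambda_m)$, numbered so that $\lambda_a<\lambda_b$ implies $a<b$. The group $\Ext_G^*(\nabla(\lambda_a),\nabla(\lambda_b))$ is $0$ for $a<b$ and is $k$ for $a=b$. Hence there are maps $0=M_0\to\dots\to M_m=M$ such that the cone $C_a$ of $M_{a-1}\to M_a$ is a sum of shifts of $\nabla(\lambda_a)$. By (\ref{orth}), $\Ext^*_G(\Delta(\lambda_a),M)\cong\Ext^*_G(\Delta(\lambda_a),C_a)$, which determines the shifts.
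\end{proof}

For $z\in\rho+X$, write $I(z)=\Rind_B^G(z-\rho)$. Let $\alpha$ be a simple root, $P_\alpha\supset B$ its minimal parabolic subgroup, and $\nabla_\alpha,\Delta_\alpha$ the induced and Weyl modules of the Levi factor. By \cite[II.5.2]{J},
\begin{equation}\label{rank1}
\Rind_B^{P_\alpha}(z-\rho)\cong\begin{cases}\nabla_\alpha(z-\rho)&\text{if }\pr{z}{\alpha}>0,\\0&\text{if }\pr{z}{\alpha}=0,\\ \Delta_\alpha(s_\alpha z-\rho)[-1]&\text{if }\pr{z}{\alpha}<0.\end{cases}
\end{equation}
For $\SL_2$, the Weyl and induced modules of highest weight at most $p-1$ coincide. Therefore
\begin{equation}\label{step}
I(z)\cong I(s_\alpha z)[-1]\qquad\text{if }-p\le\pr{z}{\alpha}<0.
\end{equation}
Demazure's proof of Bott's theorem thus applies under a one-sided bound on $z$.

\begin{lemma}\label{bott}
Suppose that $\pr{z}{\gamma}\ge-p$ for all $\gamma\in\Phi^+$. If $z$ is orthogonal to a root, then $I(z)=0$. Otherwise $I(z)\cong\nabla(wz-\rho)[-\ell(w)]$, where $w\in W$ makes $wz$ dominant.

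If $\pr{z}{\gamma}>-p$ for all $\gamma\in\Phi^+$, then $I(z)[-\delta(z)]$ is even.
\end{lemma}

\begin{proof}
We use induction on the number of positive roots pairing negatively with $z$. If there are none, the assertions follow from (\ref{rank1}) and Kempf's theorem. Otherwise, choose a simple root $\alpha$ with $\pr{z}{\alpha}<0$. Then $s_\alpha z$ satisfies the same hypotheses as $z$ and has one such root fewer. Apply (\ref{step}) and, for the last assertion, (\ref{delta}).
\end{proof}

\begin{defn}
Let $Q$ be a nonzero finite dimensional $G$-module whose weights lie in a single coset $\chi+\Z\Phi$. We call $Q$ \emph{admissible} if $M\otimes Q^{(1)}[-\eps(\chi)]$ is even whenever $M$ is even.
\end{defn}

Tensor products and nonzero direct summands of admissible modules are admissible. We call a dominant weight $\omega$ \emph{minuscule} if $\pr{\omega}{\gamma}\le1$ for all $\gamma\in\Phi^+$; this includes the characters of $G$.

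\begin{prop}\label{minuscule}
If $\omega$ is minuscule, then $\nabla(\omega)$ is admissible.
\end{prop}

\begin{proof}
By Lemma \ref{cells}, it suffices to consider $M=\nabla(\kappa)[-\delta(\kappa+\rho)]$. The module
\[ \nabla(\kappa)\otimes\nabla(\omega)^{(1)}\cong\Rind_B^G(\kappa\otimes\nabla(\omega)^{(1)}) \]
is an iterated extension of the complexes $I(\kappa+\rho+p\nu)$ with $\nu\in W\omega$. For $\gamma\in\Phi^+$ we have $\pr{\kappa+\rho+p\nu}{\gamma}\ge1-p$. Moreover, $\delta(\kappa+\rho+p\nu)\equiv\delta(\kappa+\rho)+\eps(\omega)$. Lemma \ref{bott} completes the proof.
\end{proof}

\section{The dominant short root in types $G_2$, $F_4$ and $E_8$}\label{short}

In this section, $G$ is simple of type $G_2$, $F_4$ or $E_8$, so that $p$ is good by $(*)$. In type $E_8$, all roots are considered short. We prove the following substitute for Proposition \ref{minuscule}.

\begin{thm}\label{quasi}
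Let $\theta$ be the dominant short root. Then $V=\nabla(\theta)$ is admissible.
\end{thm}

Normalize the invariant inner product so that $(\beta,\beta)=2$ for $\beta$ short. We have $X=\Z\Phi$, and the nonzero vectors of minimal length in $X$ are the short roots. These are also the nonzero weights of $V$. If $\beta$ is short and $\gamma\ne\pm\beta$ is a root, then $|\pr{\beta}{\gamma}|\le1$.

Fix a dominant weight $\kappa$, and put $z_0=\kappa+\rho$ and $c(\chi)=(z_0,\chi)$. The linear form $c$ is positive on $\Phi^+$, and $c(\beta)=\pr{z_0}{\beta}$ for $\beta$ short. By Lemma \ref{cells}, we must show for every dominant $\lambda$ that
\begin{equation}\label{goal}
\Ext^i_G(\Delta(\lambda),\nabla(\kappa)\otimes V^{(1)})=0\quad\text{unless}\quad i\equiv\delta(\lambda+\rho)-\delta(z_0).
\end{equation}
As before, $\nabla(\kappa)\otimes V^{(1)}$ is an iterated extension of the complexes $I(z_0+p\nu)$, where $\nu$ runs through the weights of $V$. Lemma \ref{bott} shows that
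\begin{equation}\label{easy}
I(z_0+p\nu)[-\delta(z_0)]\text{ is even if $c(\nu)\ge0$ or $c(\nu)<-p$.}
\end{equation}
If $\beta$ is a short root with $c(\beta)=p$, then $z_0-p\beta=s_\beta z_0$, and the same lemma gives
\begin{equation}\label{wall}
I(z_0-p\beta)\cong\nabla(\kappa)[-\ell(s_\beta)],
\end{equation}
where $\ell(s_\beta)$ is odd.

\subsection{The case $\lambda\ne\kappa$}
In view of (\ref{easy}) and (\ref{wall}), it remains to consider $z=z_0-p\beta$ for a short root $\beta$ with $0<c(\beta)<p$. We have $-2p<\pr{z}{\beta}<-p$, while $\pr{z}{\gamma}>-p$ for every other positive root $\gamma$.

Start with $w=1$. As long as the positive root $w\beta$ is not simple, choose a simple root pairing negatively with $wz$, and multiply $w$ on the left by its reflection. Such a simple root exists because $w\beta$ pairs negatively with $wz$. Inductively, every $\gamma\in\Phi^+$ with $w\gamma<0$ satisfies $\gamma\ne\beta$ and $-p<\pr{z}{\gamma}<0$, and each step increases $\ell(w)$. The process ends with $\alpha=w\beta$ simple. By (\ref{step}) and (\ref{rank1}),
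\[ I(z)\cong\Rind_{P_\alpha}^G\Delta_\alpha(z'-\rho)\,[-\ell(w)-1],\qquad z'=s_\alpha wz. \]

The $\SL_2$-highest weight of $\Delta_\alpha(z'-\rho)$ is $2p-c(\beta)-1$, which lies between $p$ and $2p-2$. Hence the kernel and cokernel of the canonical map $\Delta_\alpha(z'-\rho)\to\nabla_\alpha(z'-\rho)$ are both simple of $\SL_2$-highest weight $c(\beta)-1$. That is, both are isomorphic to $\nabla_\alpha(wz_0-\rho)$. If $\gamma>0$ and $w\gamma<0$, then $\pr{z_0}{\gamma}\le\pr{z}{\gamma}+p<p$. So Lemma \ref{bott} applies to $wz_0$ and shows that $I(wz_0)$ is a shift of $\nabla(\kappa)$. For $\lambda\neq\kappa$ we conclude that
\[ \Ext_G^*(\Delta(\lambda),I(z))\cong\Ext_G^*(\Delta(\lambda),I(z')[-\ell(w)-1]). \]
Now $\pr{z'}{\gamma}>-p$ for all $\gamma\in\Phi^+$, and $\delta(z')\equiv\delta(z_0)+\ell(w)+1$ by (\ref{delta}). Another application of Lemma \ref{bott} proves (\ref{goal}) for $\lambda\ne\kappa$.

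\subsection{Cohomology of $B$ with coefficients in $S^*(\fu^*)$}
For $\lambda=\kappa$, individual weights of $V$ do contribute classes of odd degree. We show that these cancel by comparing with the $B$-module $S=S^*(\fu^*)$. Recall from \cite[II.4.10]{J} that
\begin{equation}\label{height}
\coh^a(B,\chi)\ne0\quad\Longrightarrow\quad-\chi\in\N\Phi^+\text{ and }a\le\mathrm{ht}(-\chi).
\end{equation}
Let $V'\subset V$ be the $B$-submodule spanned by the weight spaces $V_\nu$ with $c(\nu)<-p$, and let $\ol V=V/V'$. The reduction to simple roots in the next proof is familiar from Broer's work \cite{Br}.

\begin{lemma}\label{coherent}
If $\beta$ is a positive short root, then $\coh^a(B,S\otimes(-\beta))$ is nonzero for $a=0$ and zero for $a\ge2$. Moreover, $\coh^a(B,S\otimes\ol V)=0$ for $a\ge1$.
\end{lemma}

\begin{proof}
If $\beta$ is simple, then $\fu^*$ has a $B$-stable line of weight $\beta$, and the vanishing follows from (\ref{height}). Otherwise, choose a simple root $\alpha$ with $\pr{\beta}{\alpha}=1$, and let $\fu_\alpha$ be the Lie algebra of the unipotent radical of $P_\alpha$. There is an exact sequence
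\[ 0\to S\otimes\alpha\to S\to S^*(\fu_\alpha^*)\to0. \]
The last term is a $P_\alpha$-module, so its tensor product with $-\beta$ has no $B$-cohomology by (\ref{rank1}). Thus $\coh^*(B,S\otimes(-\beta))\cong\coh^*(B,S\otimes(-s_\alpha\beta))$, and the first assertion follows by induction on the height of $\beta$.

Since $p$ is good, $\mathrm R^a\ind_B^GS=0$ for $a>0$ and $\ind_B^GS$ has a good filtration \cite[Theorems 2 and 7]{KLT}. Hence $\coh^a(B,S\otimes V)=0$ for $a\ge1$. By the first assertion, $\coh^a(B,S\otimes V')=0$ for $a\ge2$. The long exact sequence gives the second assertion.
\end{proof}

\subsection{Cohomology of $B_1$ in low weights}
Put $L=\Delta(\kappa)^*\otimes\kappa$ and $R^b=\coh^b(B_1,L)^{(-1)}$. The weights of the $B$-module $L$ lie in $\N\Phi^+$, and its zero weight space is a trivial one-dimensional submodule. Because $p$ is odd, there is a $B$-equivariant first quadrant spectral sequence
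\begin{equation}\label{may}
E_2^{2i,j}=S^i(\fu^*)^{(1)}\otimes\coh^j(\fu,L)~\Rightarrow~\coh^{2i+j}(U_1,L),
\end{equation}
whose odd columns vanish (\cite{FP2}, \cite[I.9.20]{J}). Here $\coh^j(\fu,L)$ is ordinary Lie algebra cohomology, a subquotient of $\Lambda^j(\fu^*)\otimes L$. The part of (\ref{may}) with weights in $pX$ converges to $\coh^*(B_1,L)$. In particular, the weights of $R=\bigoplus_bR^b$ lie in $\N\Phi^+$, and the edge map gives a map of $B$-modules
\[ \pi:S\to R,\qquad \pi(S^i(\fu^*))\subset R^{2i}. \]

\begin{lemma}\label{low}
Let $\eta\in\N\Phi^+$ satisfy $c(\eta)\le p$. Then $\pi$ is bijective in weight $\eta$, unless $\eta$ is a short root with $c(\eta)=p$. In that case, either $\pi$ is injective in weight $\eta$, or $R$ has no nonzero class of weight $\eta$ and odd degree.
\end{lemma}

\begin{proof}
Suppose that $0\ne\zeta\in\N\Phi^+$, that $c(\zeta)\le p$, and that $p\zeta$ is a weight of $\Lambda^j(\fu^*)\otimes L$. Then
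\[ z_0-p\zeta=\mu+\rho-\sum_{\gamma\in\Gamma}\gamma \]
for a weight $\mu$ of $\Delta(\kappa)$ and a set $\Gamma$ of $j$ positive roots. By Kostant's inequality \cite[Lemma 5.12]{K}, a vector of this form has length at most $|z_0|$, with equality only if $\mu=w\kappa$ and $\Gamma=\Phi^+\cap w(-\Phi^+)$ for some $w\in W$. On the other hand,
\[ |z_0-p\zeta|^2-|z_0|^2=p\big(p(\zeta,\zeta)-2c(\zeta)\big)\ge0. \]
So equality holds, $\zeta$ is a short root with $c(\zeta)=p$, and $wz_0=z_0-p\zeta=s_\zeta z_0$. It follows that $w=s_\zeta$. Thus $p\zeta$ occurs just once in $\Lambda^*(\fu^*)\otimes L$, in the odd degree $\ell(s_\zeta)$.

Consequently, the $E_2$-page of (\ref{may}) in weight $p\eta$ consists of the weight space $S_\eta$ in the bottom row, and of nothing else unless $\eta$ is a short root with $c(\eta)=p$. In that case there is at most one further basis vector, of odd total degree. If it supports a nonzero differential, no odd class survives. Otherwise, nothing in the bottom row is a boundary.
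\end{proof}

\subsection{Completion of the proof of Theorem \ref{quasi}}
Let $N$ be a finite dimensional $B$-module all of whose weights satisfy $c\ge-p$. Consider the Lyndon--Hochschild--Serre spectral sequence
\begin{equation}\label{lhsB}
\coh^a(B,R^b\otimes N)~\Rightarrow~\Ext_G^{a+b}\big(\Delta(\kappa),\Rind_B^G(\kappa\otimes N^{(1)})\big).
\end{equation}
By Lemma \ref{low}, the weights of $\ker\pi$ and $\operatorname{coker}\pi$ satisfy $c\ge p$. Their tensor products with $N$ therefore have no higher $B$-cohomology, by (\ref{height}). Hence
\begin{equation}\label{onto}
\coh^a(B,S\otimes N)\to\coh^a(B,R\otimes N)\quad\text{is surjective for }a\ge1.
\end{equation}

We claim that for $b$ odd, all weights of $R^b$ satisfy $c>p$. If not, Lemma \ref{low} provides a short root $\beta$ with $c(\beta)=p$ such that $\pi$ is injective in weight $\beta$. Take $N=-\beta$. By Lemma \ref{coherent}, $S$ has a $B$-stable line of weight $\beta$, so $\coh^0(B,R^{b}\otimes N)\ne0$ for some even $b$. By (\ref{onto}) and Lemma \ref{coherent}, the sequence (\ref{lhsB}) is concentrated in the columns $a=0,1$ and so degenerates. Its abutment is then nonzero in an even degree, contrary to (\ref{wall}). This proves the claim.

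Now take $N=\ol V$. The columns $a\ge1$ of (\ref{lhsB}) vanish by (\ref{onto}) and Lemma \ref{coherent}. The rows with $b$ odd vanish by the claim and (\ref{height}). Thus $\Ext^*_G(\Delta(\kappa),\Rind_B^G(\kappa\otimes\ol V^{(1)}))$ lies in even degrees. By (\ref{easy}), the same holds with $V'$ in place of $\ol V$. This proves (\ref{goal}) for $\lambda=\kappa$. \qed

\section{Summands of tensor products and $G_1$-cohomology}\label{summands}

We return to the setting of \S\ref{even}. By a \emph{basic module} we mean $\nabla(\omega)$, where $\omega$ is either minuscule or the dominant short root of a factor of type $G_2$, $F_4$ or $E_8$. Such a factor is a direct factor of $G$, and $\delta$ is additive for direct products. So all basic modules are admissible, by Proposition \ref{minuscule}, Theorem \ref{quasi} and the K\"unneth formula. A \emph{test module} is a nonzero direct summand of a tensor product of basic modules. Test modules are admissible and have good filtrations.

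Every $\nabla(\lambda)$ is a section of a good filtration of some tensor product of basic modules. Indeed, this is a statement about characters, so it may be checked in characteristic zero. There the family of basic modules is closed under duality. It is also faithful, because each simple factor acts nontrivially on one of them and the minuscule weights represent all of $X/\Z\Phi$. Hence every irreducible representation occurs in a tensor product of them.

\begin{lemma}\label{enough}
Let $E$ be a finite dimensional $G$-module and $E'$ a nonzero subquotient. There is a test module $Q$ such that $(E'\otimes Q)^G\ne0$ and such that $E''\otimes Q$ has a good filtration for every subquotient $E''$ of $E$.

If $G=\GL(V)$, then $Q$ can be taken to be a summand of some $V^{\otimes a}\otimes(V^*)^{\otimes b}$.
\end{lemma}

\begin{proof}
Choose $r\geq 1$ with $p^r>|\pr{\eta}{\alpha}|$ for all weights $\eta$ of $E$ and all simple roots $\alpha$. Choose $\sigma\in X$ with $\pr{\sigma}{\alpha}=p^r-1$ for all simple $\alpha$. The Steinberg module $\nabla(\sigma)$ is simple, projective and injective over the $r$-th Frobenius kernel $G_r$. Hence the $\nabla(\sigma)$-isotypic part of any $G$-module, taken for the action of $G_r$, is a direct summand over $G$. Its composition factors have highest weights $\sigma+p^r\chi$ with $\chi$ dominant \cite[II.10.2--II.10.5]{J}.

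Let $Q_1$ be this summand of a tensor product of basic modules having $\nabla(\sigma)$ as a section. Then $Q_1$ is a test module. If $\nabla(\tau)$ is a section of $Q_1$, then $\tau+\eta$ is dominant for every weight $\eta$ of $E$. So $\nabla(\tau)\otimes E''\cong\Rind_B^G(\tau\otimes E'')$ has a good filtration, and hence so does $E''\otimes Q_1$.

Let $\nabla(\lambda)$ be a section of $E'\otimes Q_1$, and let $Q_2$ be a tensor product of basic modules having $\Delta(\lambda)^*$ as a section of a good filtration. By (\ref{orth}), the module $Q=Q_1\otimes Q_2$ has the required properties. For $\GL(V)$, the same argument works with $V$ and $V^*$ as the only basic modules.
\end{proof}

For $M\in\cD$, we write
\[ \cH^j(M)=\coh^j(G_1,M)^{(-1)},\qquad A=\cH^*(k). \]
Each $\cH^j(M)$ is a finite dimensional $G$-module, and $\cH^*(M)$ is a graded $A$-module. For a $G$-module $Q$, we have $\cH^*(M\otimes Q^{(1)})=\cH^*(M)\otimes Q$.

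\begin{prop}\label{lift}
Let $M\in\cD$ and let $E'$ be a nonzero subquotient of $\cH^j(M)$. There is a test module $Q$ such that $(E'\otimes Q)^G\neq0$, the functor $(-\otimes Q)^G$ is exact on subquotients of $\cH^j(M)$, and restriction to $G_1$ is an isomorphism
\[ \coh^j(G,M\otimes Q^{(1)})~\stackrel{\sim}{\to}~(\cH^j(M)\otimes Q)^G. \]
\end{prop}

\begin{proof}
Apply Lemma \ref{enough} to $E=\bigoplus_{b\le j}\cH^b(M)$. In the spectral sequence
\begin{equation}\label{lhsG}
\coh^a(G,\cH^b(M)\otimes Q)~\Rightarrow~\coh^{a+b}(G,M\otimes Q^{(1)}),
\end{equation}
all terms with $a>0$ and $b\le j$ then vanish.
\end{proof}

\begin{thm}\label{parity}
If $M$ is even and $\chi$ is a weight of $\cH^j(M)$, then $j\equiv\eps(\chi)$. Consequently, a distinguished triangle $M'\to M\to M''\to M'[1]$ with $M',M,M''$ even induces an exact sequence
\[ 0\to\cH^*(M')\to\cH^*(M)\to\cH^*(M'')\to0. \]
\end{thm}

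\begin{proof}
Let $E'$ be the direct summand of $\cH^j(M)$ with weights in $\chi+\Z\Phi$, and choose $Q$ as in Proposition \ref{lift}. The weights of $Q$ lie in $-\chi+\Z\Phi$, and $\coh^j(G,M\otimes Q^{(1)})\ne0$. Since $Q$ is admissible, $j\equiv\eps(\chi)$. The connecting map $\cH^j(M'')\to\cH^{j+1}(M')$ vanishes because its source and target have no weight in common.
\end{proof}

\begin{cor}\label{odd}
If $p$ is odd, then $\coh^j(G_1,\nabla(\lambda))=0$ unless $j\equiv\delta(\lambda+\rho)+\eps(\lambda)$. The algebra $A$ is concentrated in even degrees if $p$ is odd or if $X/\Z\Phi$ has no $2$-torsion. In all cases, $A$ is commutative.
\end{cor}

\begin{proof}
The scheme-theoretic center of $G$ acts on $\coh^*(G_1,\nabla(\lambda))$ through $\lambda$. So every weight $\chi$ of $\cH^*(\nabla(\lambda))$ satisfies $p\chi\in\lambda+\Z\Phi$. For $p$ odd this gives $\eps(\chi)\equiv\eps(\lambda)$. If $p=2$, $\lambda=0$ and $X/\Z\Phi$ has no $2$-torsion, it gives $\chi\in\Z\Phi$. Now apply Theorem \ref{parity} to $\nabla(\lambda)[-\delta(\lambda+\rho)]$. The last assertion follows from graded commutativity.
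\end{proof}

\section{The algebra $\coh^*(G_1,k)$}\label{algebra}

We recall what is known about the spectrum of $A$. We regard $\cN$ as a reduced variety.

\begin{thm}[\cite{FP3}, \cite{J1}, {\cite[Theorem 5.2]{SFB}}]\label{known}
There is a $G$-equivariant homomorphism $S^*(\fg^*)\to A$ sending $\fg^*$ to $A^2$, over which $\cH^*(M)$ is a finite module for every $M\in\cD$. The induced morphism $\operatorname{Spec}A\to\fg$ is injective on $k$-points and has image $\cN$.
\end{thm}

The passage from parity to ring structure rests on the following observation.

\begin{lemma}\label{free}
Let $M$ be a parity complex, let $0\ne\xi\in\coh^j(G,M)$, and let $v\in\cH^j(M)$ be the restriction of $\xi$. Then $Av$ is a free $A$-module with basis $v$, and $\cH^*(M)/Av\cong\cH^*(M')$ for a parity complex $M'$.
\end{lemma}

\begin{proof}
After a shift we may assume $j=0$, and then $M$ is even. Let $M'$ be the cone of $\xi:k\to M$. By (\ref{orth}), $\Ext^*_G(\Delta(\lambda),k)$ is zero for $\lambda\ne0$ and is spanned by the identity for $\lambda=0$. So $\xi$ induces an injection on $\Ext^*_G(\Delta(\lambda),-)$ for all $\lambda$. Therefore $\Ext^*_G(\Delta(\lambda),M')$ is a quotient of $\Ext^*_G(\Delta(\lambda),M)$, and $M'$ is even. Apply Theorem \ref{parity} to the triangle $k\to M\to M'\to k[1]$.
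\end{proof}

From now on, $G$ is any connected reductive group satisfying $(*)$.

\begin{thm}\label{domain}
The algebra $A$ is an integrally closed domain. It is concentrated in even degrees if $p$ is odd or if $X/\Z\Phi$ has no $2$-torsion. For every dominant $\lambda$, the $A$-module $\cH^*(\nabla(\lambda))$ is torsion-free.

Moreover, let $J\subset A$ be a nonzero homogeneous $G$-stable ideal. If $f$ lies in the fraction field of $A$ and $fJ\subset A$, then $f\in A$.
\end{thm}

\begin{proof}
There is a central extension $\widetilde G\to G$ by a torus $Z$ such that $\widetilde G$ has simply connected derived group. Then $G_1=\widetilde G_1/Z_1$ with $Z_1$ diagonalizable, so $\coh^*(G_1,M)=\coh^*(\widetilde G_1,M)$ for every $G$-module $M$. We may thus assume that the derived group of $G$ is simply connected. By Corollary \ref{odd}, $A$ is commutative and the assertion about degrees holds.

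Let $M$ be a parity complex. The finite graded $A$-module $\cH^*(M)$ has finitely many associated primes, all homogeneous. They are permuted by the connected group $G$, so each is $G$-stable. Let $\mathfrak p$ be one of them. The elements of $\cH^*(M)$ annihilated by $\mathfrak p$ form a nonzero graded $G$-submodule; let $E'\subset\cH^j(M)$ be a nonzero homogeneous component of it. Proposition \ref{lift} gives a test module $Q$ and a nonzero $v\in(E'\otimes Q)^G$ which is the restriction of a class in $\coh^j(G,M\otimes Q^{(1)})$. As $M\otimes Q^{(1)}$ is a parity complex, $v$ has zero annihilator by Lemma \ref{free}. But $\mathfrak pv=0$, so $\mathfrak p=0$. Taking $M=k$, we see that $A$ is a domain. In general, we see that $\cH^*(M)$ is torsion-free for every parity complex $M$, and in particular for $M=\nabla(\lambda)$.

Next let $J$ and $f$ be as in the statement, and choose $j$ with $J\cap A^j\ne0$. Proposition \ref{lift} gives a test module $Q$ and a nonzero $v\in((J\cap A^j)\otimes Q)^G$ which is the restriction of a class in $\coh^j(G,Q^{(1)})$. By Lemma \ref{free} and the preceding paragraph, $(A\otimes Q)/Av$ is torsion-free. The element $fv$ lies in $A\otimes Q$, and its image in this quotient is killed by a denominator of $f$. Hence $fv\in Av$, and so $f\in A$.

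Finally, the normalization of $A$ is finite over $A$, so its conductor is a nonzero ideal. This ideal is stable under all automorphisms of $A$, and hence is homogeneous and $G$-stable. Taking it for $J$ shows that $A$ is integrally closed.
\end{proof}

By Theorems \ref{known} and \ref{domain}, the variety $\cN$ is irreducible. There are only finitely many nilpotent orbits \cite[2.8]{J2}, so $\cN$ contains a dense open orbit $\cO$. Fix $x\in\cO$, let $G_x$ be its scheme-theoretic centralizer, and let $C=(G_x)_{\mathrm{red}}$.

\begin{thm}\label{main}
There is a subgroup scheme $K$ with $C\subset K\subset G_x$ and an isomorphism of $G$-algebras
\[ \coh^*(G_1,k)^{(-1)}~\cong~k[G/K]. \]
If $G_x$ is smooth, then $\coh^*(G_1,k)^{(-1)}\cong k[\cO]$ is the normalization of $k[\cN]$, with the homogeneous functions of degree $i$ placed in cohomological degree $2i$.
\end{thm}

\begin{proof}
Let $Y=\operatorname{Spec}A$, a normal variety, and let $y\in Y$ be the unique point over $x$. Its stabilizer $K$ is a subgroup scheme of $G_x$ with the same $k$-points, so it contains $C$. The orbit $Y^\circ\cong G/K$ of $y$ is the preimage of $\cO$, and hence is open. Being the unique dense orbit, $\cO$ is stable under scalars. Thus the ideal $J$ of $Y\setminus Y^\circ$ is nonzero, homogeneous and $G$-stable. Any regular function $f$ on $Y^\circ$ satisfies $fJ^m\subset A$ for some $m$. Theorem \ref{domain} now gives $A=k[Y^\circ]$.

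If $G_x$ is smooth, then $K=G_x$, so $Y^\circ\to\cO$ is an isomorphism. The finite morphism $Y\to\cN$ is therefore the normalization. The gradings correspond as stated because $\fg^*$ maps to $A^2$.
\end{proof}

The centralizer $G_x$ is smooth for $G=\GL_n$. It is also smooth for $G$ simple and $p$ very good, that is, good and not a divisor of $n$ in type $A_{n-1}$ (see \cite{He}). In these cases, the individual cohomology groups can be described by induction from a parabolic subgroup. For $p>h$, the following corollary recovers the formula $\ind_B^GS^i(\fu^*)$ of \cite{AJ}.

\begin{cor}
Suppose that $p$ is good and $G_x$ is smooth. Let $\fg=\bigoplus_m\fg(m)$ be the grading given by a cocharacter associated to $x$, let $P$ be the parabolic subgroup with Lie algebra $\bigoplus_{m\ge0}\fg(m)$, and let $\fn=\bigoplus_{m\ge2}\fg(m)$. Then
\[ \coh^{2i+1}(G_1,k)=0,\qquad\coh^{2i}(G_1,k)^{(-1)}\cong\ind_P^GS^i(\fn^*). \]
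\end{cor}

\begin{proof}
By \cite[5.9]{J2}, $G_x\subset P$ and the $P$-orbit of $x$ is dense in $\fn$. Hence $G\times^P\fn\to\cN$ is a proper birational morphism from a smooth variety. The regular functions on $G\times^P\fn$ therefore form the normalization of $k[\cN]$.
\end{proof}

\section{Computations for $\GL_n$ and $\SL_n$}\label{typeA}

In this section, $p$ and $n$ are arbitrary and $V=k^n$. Let $\Po$ be the category of strict polynomial functors \cite{FS}, and let $F_d=(\otimes^d)^{(1)}\in\Po$. By \cite[Theorems 1.5 and 1.8]{FF}, the bifunctor cohomology of the twisted $d$-th tensor power of $\gl$ is
\begin{equation}\label{stable}
\Ext^*_\Po(F_d,F_d)~\cong~(k[e]/e^p)^{\otimes d}\otimes k\Sym_d,\qquad e\in\Ext^2_\Po(F_1,F_1).
\end{equation}
A basis is formed by the tensor products of powers of $e$, composed with permutations of the factors. This group computes the cohomology of $\GL_n$ when $n\ge pd$. We now show that no new classes appear for smaller $n$.

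\begin{prop}\label{surj}
For all $n$ and $d$, evaluation on $V$ is a surjection
\[ \Ext^*_\Po(F_d,F_d)\to\Ext^*_{\GL_n}(F_d(V),F_d(V))=\coh^*(\GL_n,(\gl_n^{\otimes d})^{(1)}). \]
\end{prop}

\begin{proof}
Choose $N\ge pd$. Evaluation on $k^N$ identifies functors of degree $pd$ with polynomial $\GL_N$-modules of degree $pd$, and it preserves $\Ext$-groups \cite[3.2, 3.13]{FS}. The module $F_d(k^N)$ is a parity complex by Proposition \ref{minuscule}. By the proof of Lemma \ref{cells}, $F_d$ is therefore an iterated extension of shifted Schur functors $S_\nu[-i]$, where $i\equiv i_\nu$ for an integer $i_\nu$ depending only on $\nu$. The functor $F_d$ is self-dual, so it is also an iterated extension of shifted Weyl functors $W_\nu[i]$ with $i\equiv i_\nu$.

Consider the following property of a pair $(M,M')$ of bounded complexes of functors: the map $\Ext^*_\Po(M,M')\to\Ext^*_{\GL_n}(M(V),M'(V))$ is surjective, and both sides lie in even degrees. It holds for $(W_\nu[i],S_\mu[-j])$ with $i\equiv i_\nu$ and $j\equiv i_\mu$. Indeed, by (\ref{orth}) both sides vanish unless $\nu=\mu$, and then both are spanned by the canonical map $W_\nu\to S_\nu$, in the even degree $i+j$. The property passes to extensions in either variable, since the long exact sequences break up into short ones. So it holds for $(F_d,F_d)$.
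\end{proof}

\begin{thm}\label{GL}
For $G=\GL_n$, the map $S^*(\fg^*)\to A$ induces an isomorphism $k[\cN]\cong A$. Thus
\[ \coh^*((\GL_n)_1,k)~\cong~k[x_{ij}]\big/\big((x^p)_{ij},\,c_1(x),\dots,c_n(x)\big),\qquad\deg x_{ij}=2. \]
\end{thm}

\begin{proof}
The class $e$ restricts to an element $\bar e\in(A^2\otimes\End(V))^G$. By Theorem \ref{main}, $\bar e$ is an equivariant map $\cO\to\End(V)$, homogeneous of degree one. Its value at $x$ commutes with $G_x$ and so is a polynomial in $x$. By equivariance and homogeneity, $\bar e$ is a scalar multiple of the inclusion of $\cO$. Hence the matrix entries of $\bar e$ lie in the subalgebra $A'=k[\cN]$ of $A$. By (\ref{stable}) and Proposition \ref{surj}, the image of the restriction map
\[ \coh^*(G,(\gl_n^{\otimes d})^{(1)})\to A\otimes\gl_n^{\otimes d} \]
is contained in $A'\otimes\gl_n^{\otimes d}$ for every $d$.

Suppose that $E'=(A/A')^j$ is nonzero. Choose $Q$ as in Proposition \ref{lift}, taking it to be a summand of some $V^{\otimes a}\otimes(V^*)^{\otimes b}$, as Lemma \ref{enough} allows. Scalar matrices act trivially on $A$, so $a=b$ and $Q$ is a summand of $\gl_n^{\otimes a}$. The map $\coh^j(G,Q^{(1)})\to(E'\otimes Q)^G$ is then both surjective and zero, although its target is nonzero. This contradiction shows that $A=A'$.

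The presentation follows from the theorem of Muthiah, Weekes and Yacobi \cite{MWY} that the equations $x^m=0$, $c_1(x)=\dots=c_n(x)=0$ define a reduced scheme, for every $m\geq 1$ and over any field.
\end{proof}

The first assertion of Theorem \ref{GL} can also be deduced from Theorem \ref{main} and Donkin's theorem \cite{D} that closures of conjugacy classes of matrices are normal. Donkin proves in addition that their coordinate algebras have good filtrations. This gives a formula for once twisted coefficients which needs no stable range. It applies, for example, to $M=\gl_n^{\otimes d}$ and to $M=S^d(\gl_n)$.

\begin{cor}
Write $n=pm+s$ with $0\le s<p$, and let $x$ be nilpotent of Jordan type $(p^m,s)$. If $M$ is a finite dimensional $\GL_n$-module with a good filtration, then $\coh^*(\GL_n,M^{(1)})$ vanishes in odd degrees, and
\[ \coh^*(\GL_n,M^{(1)})~\cong~(k[\cN]\otimes M)^{\GL_n}~\cong~M^{(\GL_n)_x}. \]
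\end{cor}

\begin{proof}
The spectral sequence $\coh^a(\GL_n,A^b\otimes M)\Rightarrow\coh^{a+b}(\GL_n,M^{(1)})$ is concentrated in the column $a=0$. The orbit of $x$ is $\cO$, and the second isomorphism is Frobenius reciprocity for $k[\cN]=k[\cO]$.
\end{proof}

One case of (\ref{intro}) remains, in which $p$ is good but $G_x$ is not smooth.

\begin{prop}\label{SL}
If $G=\SL_n$ and $n=pm$, then $\coh^*(G_1,k)^{(-1)}\cong k[G/C]$.
\end{prop}

\begin{proof}
The element $x$ has Jordan type $(p^m)$, so its centralizer in $\GL_n$ is $\GL_m(k[t]/t^p)$. On this group, the determinant of $V$ is $\phi^p$, where $\phi(g)=\det(g\bmod t)$. Hence $G_x=\phi^{-1}(\mu_p)$ and $C=\ker\phi$, and the group $K$ of Theorem \ref{main} is either $C$ or $G_x$. Since $G_x$ contains the scheme-theoretic center of $G$, it suffices to show that the center acts nontrivially on $A$.

Write $\rho=(n-1,\dots,1,0)$ modulo $(1,\dots,1)$. Let $\nu$ be the weight of $\Lambda^m(V)$ having entries $1$ in the $m$ positions where the entry of $\rho$ is divisible by $p$. Then $\rho+p\nu$ is a permutation of $(n,\dots,2,1)$, so $I(\rho+p\nu)$ is a shift of $k$ by Lemma \ref{bott}. The module $\Lambda^m(V)^{(1)}$ is an iterated extension of the complexes $I(\rho+p\nu')$ with $\nu'\in W\nu$, whose $G$-cohomology groups all lie in degrees of the same parity. Therefore $\coh^*(G,\Lambda^m(V)^{(1)})\ne0$, and Lemma \ref{free} gives $(A\otimes\Lambda^m(V))^G\ne0$. As $0<m<n$, the center acts on $\Lambda^m(V)$ by a nontrivial character, and so it acts nontrivially on $A$.
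\end{proof}

\end{document}
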